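# Rigidity of totally Anosov abelian actions without the Cartan condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the Kalinin–Spatzier classification of Cartan actions to actions with coarse Lyapunov foliations of arbitrary dimension. We assume no invariant measure, conformality, pinching or non-resonance. In particular, every totally nonsymplectic, totally Anosov action of $\mathbb Z^k$ or $\mathbb R^k$ on a closed manifold is smoothly conjugate to an affine action on an infranilmanifold, or to its suspension.

## 1. Introduction

Throughout, "smooth" means $C^\infty$, $M$ is a closed connected manifold, and $A=\mathbb R^k$, $k\ge2$, acts smoothly and locally freely on $M$, with orbit foliation $\mathcal O$. We write $gx$ for the action and $g^t$ for $tg$.

An element $g$ is *Anosov* if there is an invariant splitting $TM=E^s_g\oplus T\mathcal O\oplus E^u_g$ with $E^s_g$ uniformly contracted and $E^u_g$ uniformly expanded. The action is *totally Anosov* if the Anosov elements are dense. It then has a coarse Lyapunov splitting
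$$TM=T\mathcal O\oplus\bigoplus_\chi E^\chi .$$
Each *coarse weight* $\chi$ is a nonzero functional on $A$, defined up to a positive factor. The bundle $E^\chi$ is tangent to a foliation $W^\chi$ and is contracted by $g$ exactly when $\chi(g)<0$. The hyperplanes $\ker\chi$ are the *walls*.

The action is *totally Cartan* if every $E^\chi$ is a line bundle. It is *totally nonsymplectic* (TNS) if $\chi$ and $-\chi$ are never both coarse weights. For a $\mathbb Z^k$-action these terms refer to its suspension.

### Previous results

Kalinin and Spatzier [KS, Theorem 1.3] proved that a totally Cartan action is homogeneous on a finite cover, provided that $k\geq3$, there is an ergodic invariant measure of full support, and every one-parameter subgroup has a dense orbit. They also classified a class of nondegenerate TNS Cartan $\mathbb Z^k$-actions [KS, Corollary 1.4]. To my knowledge, the strongest later results are the following.

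- Spatzier and Vinhage [SV] classified cone transitive totally Cartan actions. Those with no non-Kronecker rank one factor on any finite cover are affine up to finite cover. Vinhage [V] showed that "totally" cannot be dropped.
- Damjanović, Spatzier, Vinhage and Xu [DSVX, Theorems 2.6, 2.7] allow $\dim E^\chi>1$ and obtain bi-homogeneous models. Besides a transitivity or accessibility condition, they assume an invariant volume and conformality on the Oseledets spaces.
- For TNS $\mathbb Z^k$-actions on arbitrary manifolds, Kalinin and Sadovskaya [KSa1, KSa2] and Damjanović and Xu [DX] proved rigidity under additional joint integrability, non-resonance or pinching conditions.
- Rodriguez Hertz and Wang [RW] settled the case of Anosov $\mathbb Z^k$-actions without rank one factors when $M$ is already known to be an infranilmanifold.

### New results

For a coarse weight $\chi$, consider two conditions.

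**(a)** Any two points of $M$ are joined by a path with finitely many legs, each lying in an orbit or in a leaf of some $W^\beta$ with $\beta\ne-\chi$.

**(b)** There are $x_0\in M$ and a subset $\Theta\subset A$ such that $\Theta x_0$ is dense and
$$\sup_{g\in\Theta,\;x\in M}\|(D_xg|E^\chi)^{\pm1}\|<\infty .$$

Condition (a) holds automatically if $-\chi$ is not a coarse weight (see §2).

**Theorem A.** *Suppose that the action is totally Anosov and that each coarse weight satisfies (a) or (b).*

1. *There is a smooth invariant splitting $TM=T\mathcal O\oplus\bigoplus_\lambda E_\lambda$, indexed by distinct nonzero functionals, such that $\|Dg\,v\|=e^{\lambda(g)+o(|g|)}\|v\|$ uniformly for $v\in E_\lambda$. The action preserves a complete smooth connection with parallel torsion and curvature.*
2. *The action is smoothly conjugate to a translation action $\Gamma uK\mapsto\Gamma u\,\iota(g)K$ on a biquotient $\Gamma\backslash G/K$. Here $G$ is a Lie group, $K$ is a closed subgroup, $\Gamma$ is a discrete subgroup acting freely and properly on $G/K$, and $\iota:A\to G$ is a homomorphism whose image centralizes $K$.*
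3. *If each $E_\lambda$ has a Hölder Riemannian metric with $\|Dg\,v\|=e^{\lambda(g)}\|v\|$, then $K$ is compact. If in addition the $E_\lambda$ are line bundles, then $K$ is finite.*

**Theorem B.** *If the suspension of a smooth $\mathbb Z^k$-action on a closed connected manifold satisfies the hypotheses of Theorem A, then the $\mathbb Z^k$-action is smoothly conjugate to an affine action on an infranilmanifold.*

**Theorem C.** *Every smooth TNS totally Anosov $\mathbb Z^k$-action on a closed connected manifold is smoothly conjugate to an affine action on an infranilmanifold. Every such $\mathbb R^k$-action is smoothly conjugate to the suspension of an affine action of a lattice $\Lambda\subset\mathbb R^k$ on an infranilmanifold.*

Theorem A extends the main theorem of [KS]. Under the hypotheses of that theorem, the Hölder metric of [KS, Theorem 1.2] gives (b) with $\Theta=\ker\chi$, and part 3 makes $K$ finite. Theorem C proves the Katok–Spatzier conjecture for all TNS totally Anosov actions. It removes the additional hypotheses of [KS, KSa1, KSa2, DX] and does not assume transitivity. Jordan blocks, resonances and positively proportional exponents are all allowed.

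Two things are not proved. In the full generality of Theorem A, I do not show that $K$ can be chosen compact, as it is under the stronger hypotheses of [DSVX]. Nor do I derive (a) or (b) from the absence of rank one factors.

### Method

Two arguments are new. First, holonomies between $W^\chi$-leaves have distortion subpolynomial in the distance travelled, and this forces constant Lyapunov exponents (§3). Second, a covering count produces a Lie group with an open orbit on a leaf, although no isometries are available (§5).

The other ingredients adapt known ideas: holonomies of cocycles [ASV], nonstationary normal forms [GK], transitive groups on leaves as a source of smoothness [KaS, GS], and invariant connections [BL, KSa2]. Connections with parallel torsion are also used in recent work of Lee and Maldonado on lattice actions [LM].

## 2. Preliminaries

All foliations below have smooth leaves varying continuously in the $C^\infty$ topology. A continuous object is *smooth along* a foliation if all its leafwise derivatives exist and are continuous on $M$. By Arzelà–Ascoli, it suffices that the leafwise derivatives of each order are bounded on $M$. We write $e^{o(n)}$ for a bound that is $O(e^{\varepsilon n})$ for every $\varepsilon>0$.

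We use four standard facts. In the first three, $f$ is an automorphism of a vector bundle $V$ covering a diffeomorphism of $M$, also written $f$.

**(F1)** [M] If the spectrum of $f_*$ on continuous sections misses a circle centered at $0$, the corresponding spectral projections come from a continuous invariant splitting of $V$.

**(F2)** [BG] Let $s_1\ge s_2\ge\cdots$ denote singular values. If $s_{i+1}(f^n_x)/s_i(f^n_x)$ decays exponentially, uniformly in $x$, then $V$ has a dominated splitting of index $i$. It is continuous and unique.

**(F3)** [HPS] Dominated splittings of smooth automorphisms are Hölder. Suppose that $V$ and $f$ are smooth along an invariant foliation $\mathcal F$ and that $V=V'\oplus V''$ is continuous and invariant. If for some $n\geq1$
$$\|f^n|V''\|\,\|f^{-n}|V'\|\,\max(1,\|Df^{-n}|T\mathcal F\|)^r<1,$$
then $V'$ is $C^r$ along $\mathcal F$. This is the $C^r$ section theorem.

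**(F4)** [J] If $\mathcal F_1,\mathcal F_2$ subfoliate $\mathcal F$ and $T\mathcal F=T\mathcal F_1\oplus T\mathcal F_2$, then a function smooth along both is smooth along $\mathcal F$.

### The coarse splitting

We recall the construction (cf. [KS, §2], [SV, §4]) to make clear that it needs no measure or transitivity.

The operators $g_*$ on continuous vector fields commute, so the spectral projections of Anosov elements commute. Hence $TM$ is the direct sum of $T\mathcal O$ and the minimal nonzero intersections of stable bundles. By the stable manifold theorem, applied successively inside leaves, every intersection of stable bundles is tangent to an invariant foliation.

The elements uniformly contracting a given minimal intersection form an open convex cone $C\not\ni0$, and $C\cup-C$ is dense. Thus $C$ is a half-space $\{\chi<0\}$. This defines $\chi$ and $E^\chi$, and shows that every element off the walls is Anosov. An element of $\ker\chi$ is a limit of elements contracting $E^\chi$, so
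$$\|Dg|E^\chi\|\le C_\varepsilon e^{\varepsilon|g|}\qquad(g\in\ker\chi,\ \varepsilon>0).\tag{1}$$

Let $c$ be Anosov. A half-circle from $-c$ to $c$ in a generic plane through $c$ crosses each wall once, one at a time. Taking $E^s_c\cap E^s_{c'}$ for $c'$ on this half-circle gives:

**(F5)** The coarse bundles in $E^s_c$ can be ordered so that every partial sum is tangent to a foliation. The same holds for $E^u_c$.

By (F5) and local product structure, nearby points, and hence any two points, are joined by a path with legs in orbits and coarse leaves. So (a) holds whenever $-\chi$ is not a coarse weight.

Finally, the closing lemma for Anosov actions [SV, §4], applied at a recurrent point of an Anosov element, gives a compact orbit. Fix a point $p$ on it. Its stabilizer is a lattice in $A$.

### Narrow bundles

An *$A$-bundle* is a vector bundle over $M$ with a linear lift of the action. Call it *narrow* if it has a continuous invariant splitting $V=\bigoplus V_\nu$, indexed by distinct functionals on $A$ (its *weights*), such that
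$$\|gv\|\le C_\varepsilon e^{\nu(g)+\varepsilon|g|}\|v\|\qquad(v\in V_\nu,\ g\in A,\ \varepsilon>0).$$
Applying this to $g^{-1}$ gives the matching lower bound. Duals and tensor products of narrow bundles are narrow. A continuous invariant section is bounded, so it lies in $V_0$. The splitting is dominated for a generic $g$, so it is Hölder when $V$ is a smooth $A$-bundle.

## 3. Holonomies and constant exponents

From now on we assume the hypotheses of Theorem A. Fix a coarse weight $\chi$ and put
$$W=W^\chi,\qquad E=E^\chi,\qquad m=\dim E,\qquad H=\ker\chi .$$
Let $B(x,R)$ be the ball in the leaf $W(x)$. Scale the metric so that unit balls lie well inside foliation charts. Fix $b\in A$ with
$$bp=p,\qquad \|Db|E\|\le e^{-2}.$$

Fix $a\in H$ lying on no other wall. Let $W^s$ and $W^u$ be the foliations tangent to $\bigoplus_{\beta(a)<0}E^\beta$ and $\bigoplus_{\beta(a)>0}E^\beta$. Each of these bundles is an intersection of two stable bundles. Every $W^\beta$ with $\beta\ne\pm\chi$ subfoliates $W^s$ or $W^u$.

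Call an invariant subbundle $\mathcal U$ of a smooth $A$-bundle *neutral* if it is Hölder, is smooth along $W$, and satisfies $\|g|\mathcal U\|\le C_\varepsilon e^{\varepsilon|g|}$ for all $g\in H$ and $\varepsilon>0$. By (1) and the chain rule,
$$\text{the derivatives along $W$ of any fixed order of $a^{\pm n}$, on $M$ and on $\mathcal U$, are } e^{o(n)}.\tag{2}$$

**Lemma 1.** *Let $\mathcal U$ be neutral and let $y\in W^s(x)$. Sliding along $W^s$ defines a diffeomorphism $h_{xy}:W(x)\to W(y)$, which has a smooth linear lift to $\mathcal U$. The following hold, with $d_s$ and $d_W$ the leafwise distances.*

1. *The maps and their lifts satisfy $gh_{xy}=h_{gx,gy}\,g$, $\ h_{yx}=h_{xy}^{-1}$, and $h_{xy}=h_{z,h_{xy}z}$ for $z\in W(x)$.*
2. *$d_s(z,h_{xy}z)\le C(1+d_s(x,y)+d_W(x,z))^C$.*
3. *For all $r$ and $\varepsilon>0$, the $r$-jets at $x$ of $h_{xy}$ and its lift are bounded by $C_{r,\varepsilon}(1+d_s(x,y))^\varepsilon$.*
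4. *The lift preserves every Hölder invariant section of $\mathcal U$.*

*The same statements hold for $W^u$.*

*Proof.* For small $\delta>0$, the element $c=a+\delta b$ is Anosov with $E^s_c=TW^s\oplus E$. Inside a stable leaf of $c$, the foliations $W^s$ and $W$ have local product structure. Any two points at distance $R$ in that leaf become close after $O(\log(2+R))$ iterates of $c$. So the product structure is global. This defines $h_{xy}$ and proves items 1 and 2 for it.

For small $\delta$, the element $c$ contracts $TW^s$ faster than $E$. By (F3) for $c^{-1}$, the bundle $TW^s$ is smooth along the stable foliation of $c$. Hence $h_{xy}$ is smooth, with uniformly bounded derivatives of each order on $B(x,1)$ when $d_s(x,y)$ is bounded.

To construct the lift, for nearby $z,z'$ let $I_{zz'}:\mathcal U_z\to\mathcal U_{z'}$ be parallel transport in the ambient bundle along the short geodesic, followed by orthogonal projection. For $z'=h_{xy}z$ and large $n$, put
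$$\Phi_n(z)=a^{-n}\circ I_{a^nz,\,a^nz'}\circ a^n .$$
The expression $a^{-1}I_{aw,aw'}a-I_{ww'}$ is Hölder in $(w,w')$ and vanishes on the diagonal. The points $a^nz$ and $a^nz'$ approach each other exponentially. So, by (2), $\Phi_{n+1}-\Phi_n$ is exponentially small in $C^0(B(x,1))$ and is $e^{o(n)}$ in each $C^j$. The interpolation inequality
$$\|u\|_{C^j}\le C\|u\|_{C^0}^{1/2}\|u\|_{C^{2j}}^{1/2}$$
shows that $\Phi_n$ converges in every $C^j$, uniformly for $d_s(x,y)\le1$. The limit is the lift.

The limit is unchanged if $I$ is replaced by another Hölder family equal to the identity on the diagonal. This gives item 1. If $\sigma$ is Hölder and invariant, then $\Phi_n(z)\sigma(z)-\sigma(z')$ is exponentially small, which gives item 4.

For item 3, choose $n=O(\log(2+d_s(x,y)))$ with $d_s(a^nx,a^ny)\le1$. Write $h_{xy}=a^{-n}h_{a^nx,a^ny}a^n$ and use (2). For $W^u$, replace $a$ by $a^{-1}$. ∎

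An *$su$-path* $\gamma$ is a path with legs in $W^s$ and $W^u$. Let $h_\gamma$ be the composition of the holonomies of its legs.

**Lemma 2.** *Suppose that $\chi$ satisfies (a). There is $N$ such that every $x\in M$ can be written as*
$$x=\psi(y),\qquad y\in B(p,N),\qquad \psi=h_\gamma\circ g:W(p)\to W(x),$$
*where $|g|\le N$ and $\gamma$ is an $su$-path from $gy$ to $x$ with at most $N$ legs, each of length at most $N$. Moreover, for each $r$, uniformly in $x$,*
$$\text{the $r$-jets of $b^n\psi b^{-n}$ at $b^ny$, and of its inverse at $b^nx$, are } e^{o(n)}.\tag{3}$$
*The same bounds hold for the lifts to a neutral bundle.*

*Proof.* Let $R_j$ be the set of endpoints of paths from $p$ with at most $j$ legs in $\mathcal O,W,W^s,W^u$, each of length at most $j$. These sets are compact and cover $M$. By Baire's theorem, some $R_j$ has an interior point $o$.

Given $x$, choose such a path from $x$ to $o$. By continuity of the foliations, all points near $x$ are joined to $R_j$ by paths with the same number of legs and bounded lengths. By compactness, $M=R_{j'}$ for some $j'$.

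Move the orbit legs to the start of the path, using invariance of the foliations. By Lemma 1, a $W^s$- or $W^u$-leg followed by a $W$-leg can be replaced by legs in the opposite order, with controlled lengths. A bounded number of these moves gives the required form.

Finally, $b^n\psi b^{-n}=h_{b^n\gamma}\circ g$, and $b^n\gamma$ has at most $N$ legs of length at most $Ce^{Cn}$. So (3) follows from Lemma 1(3). ∎

**Proposition 3.** *The bundle $TM$ is narrow, and its zero weight bundle is $T\mathcal O$.*

*Proof.* Let $e^{\ell_1}\ge\dots\ge e^{\ell_m}$ be the moduli of the eigenvalues of $D_pb|E$. We claim that
$$\log s_i(D_xb^n|E)=n\ell_i+o(n)\quad\text{uniformly in }x\in M.\tag{4}$$

Suppose (a) holds. Given $\varepsilon>0$, any product of $n$ matrices close enough to $D_pb|E$ satisfies $|\log s_i-n\ell_i|\le\varepsilon n+C_\varepsilon$, by persistence of the invariant cones at the spectral gaps. Since $b^ny\to p$ uniformly on $B(p,N)$, (4) holds on that ball. For general $x=\psi(y)$ as in Lemma 2, we have on $E$
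$$D_xb^n=D_{b^ny}(b^n\psi b^{-n})\circ D_yb^n\circ(D_y\psi)^{-1}.$$
So (4) follows from (3).

Suppose (b) holds. By commutativity, the singular values of $Db^n|E$ at $gx_0$, for $g\in\Theta$, agree with those at $x_0$ up to a factor independent of $g$ and $n$. By density the same is true at every point, including $p$. This again gives (4).

By (F2), $E$ has a dominated splitting for $b$, with one summand for each distinct value $\ell$ among the $\ell_i$. It is $A$-invariant by uniqueness. Up to bounded factors, the singular values of $Db^n|E$ are those of the summands, listed in order of domination. So $Db^n$ multiplies norms on the summand for $\ell$ by $e^{n\ell+o(n)}$.

By (1) and $A=H\oplus\mathbb Rb$, this summand has the weight $\lambda$ defined by $\lambda|H=0$ and $\lambda(b)=\ell$. This is a positive multiple of $\chi$. Now let $\chi$ vary. ∎

## 4. Polynomial sections

This section is a version of normal form theory [GK]. We define polynomials by their growth, which makes holonomy invariance easy to check.

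Let $\mathcal U$ be neutral and narrow. Given $\kappa>0$, let $\mathcal P_x(\mathcal U)$ be the space of smooth sections $\xi$ of $\mathcal U$ over $W(x)$ such that
$$\|b^n_*\xi\|_{C^j(B(b^nx,1))}\le e^{\kappa n+o(n)}\quad(n\to+\infty)\quad\text{for every }j .$$
Write $\mathcal P_x$ when $\mathcal U$ is the trivial line bundle.

**Lemma 4.** *For suitable $\kappa$ and $r$, the following hold.*

1. *The space $\mathcal P_x(\mathcal U)$ depends only on the leaf $W(x)$. These spaces are permuted by $A$ and by the holonomies of Lemma 1.*
2. *Taking the $r$-jet at $x$ identifies $\mathcal P_x(\mathcal U)$ with the fiber of a continuous subbundle of the bundle $J^r$ of leafwise $r$-jets. The section depends continuously on its jet, in every $C^j$ on balls of any fixed radius. In particular, on $\mathcal P_x(\mathcal U)$ the $r$-jet norm and each $C^j(B(x,1))$ norm are equivalent, uniformly in $x$.*
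3. *Every leafwise $1$-jet at $x$ is realized by an element of $\mathcal P_x(\mathcal U)$.*
4. *The evaluation map $\operatorname{ev}:W(x)\to\mathcal P_x^*$ is a proper smooth embedding.*

*Proof.* The derivatives of $b^n$ along $W$ of each positive order are $O(e^{-n})$. The derivatives of each order of $z\mapsto(b^n|\mathcal U_z)^{-1}$ are $O(e^{Ln})$, for some $L>0$ independent of the order. If $\eta$ has zero $r$-jet at $b^nx$, Taylor's formula and the chain rule therefore give
$$\|b^{-n}_*\eta\|_{C^j(B(x,1))}\le C_{j,r}\,e^{(L-r-1)n}\,\|\eta\|_{C^{j+r+1}(B(b^nx,1))}.\tag{5}$$

*Item 1.* The unit balls in the definition can be replaced by larger balls of radius $e^{o(n)}$: write $b^n_*\xi=b^{-i}_*b^{n+i}_*\xi$ with $i=o(n)$. This gives dependence only on the leaf, and $A$-equivariance. For holonomies, use
$$b^n_*(h_{xy})_*\xi=(h_{b^nx,b^ny})_*b^n_*\xi .$$
By Lemma 1(1)–(3), the map $h_{b^ny,b^nx}$, its lift, and the fiberwise inverse of its lift have derivatives $e^{o(n)}$ on $B(b^ny,1)$. So the growth condition is preserved.

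*Item 2.* The bundle $J^r$ has an invariant filtration with narrow quotients $\operatorname{Sym}^jE^*\otimes\mathcal U$. So the logarithms of the moduli in the spectrum of $b_*$ on $J^r$ belong to the set of numbers
$$\nu(b)-\lambda_1(b)-\dots-\lambda_j(b),\qquad j\ge0,$$
where $\nu$ is a weight of $\mathcal U$ and the $\lambda_i$ are weights of $E$. This set is discrete, since $-\lambda_i(b)\ge2$. Choose $\kappa>0$ outside it, with $e^\kappa$ larger than the spectral radius on $J^1$. Then choose $r>L+\kappa$. By (F1), $J^r=J^{<}\oplus J^{>}$, corresponding to the spectrum inside and outside the circle of radius $e^\kappa$.

The jet of any $\xi\in\mathcal P_x(\mathcal U)$ lies in $J^<$. If that jet is zero, (5) with $\eta=b_*^n\xi$ shows that $\xi=0$ on $B(x,1)$. Applying this to every $b^n_*\xi$ gives $\xi=0$.

Conversely, let $Q$ assign to each jet a section over the unit ball with that jet, linearly and continuously in all $C^j$ norms. For $\zeta\in J^<_x$ put
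$$\Xi(\zeta)=\lim_{n\to\infty}b^{-n}_*Q(b^n_*\zeta).$$
Consecutive terms differ by $b^{-n}_*\eta_n$, where
$$\eta_n=b^{-1}_*Q(b^{n+1}_*\zeta)-Q(b^n_*\zeta).$$
This section has zero $r$-jet at $b^nx$, and each of its $C^j$ norms is $O(e^{\kappa n}|\zeta|)$. By (5), the limit exists in each $C^j$, uniformly for $|\zeta|\le1$. It is continuous in $\zeta$ and has jet $\zeta$. The identity $\Xi(\zeta)=b^{-1}_*\Xi(b_*\zeta)$ extends it to the whole leaf and shows that it belongs to $\mathcal P_x(\mathcal U)$.

*Item 3.* By the choice of $\kappa$, the projection $J^r\to J^1$ vanishes on $J^>$. So it maps $J^<$ onto $J^1$.

*Item 4.* By item 3, $\operatorname{ev}$ is an immersion. Fix a small $\delta>0$ and put $\delta'=\delta/\|Db^{-1}|E\|$. By items 2 and 3, there is $c_0>0$ with the following property. Whenever $\delta'\le d_W(w,w')\le\delta$, some $f\in\mathcal P_w$ of norm at most $1$ has $f(w)=0$ and $|f(w')|\ge c_0$.

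For $z\in W(x)\setminus\{x\}$, this applies to $(w,w')=(b^nx,b^nz)$ for some $n\in\mathbb Z$. Then $f\circ b^n\in\mathcal P_x$ separates $x$ from $z$. Since $x$ is an arbitrary point of the leaf, $\operatorname{ev}$ is injective. If $d_W(x,z)\to\infty$, then $n\to+\infty$ and $\|f\circ b^n\|_{C^0(B(x,1))}=O(e^{-n})$. Hence $|\operatorname{ev}(z)|\to\infty$. ∎

## 5. Invariant sections are smooth

**Theorem 5.** *Every Hölder invariant section $\sigma$ of a smooth narrow $A$-bundle $V$ is smooth.*

*Proof.* By invariance, $\sigma$ is smooth along orbits. We will show that it is smooth along each coarse foliation $W$. Then (F4) and (F5) give smoothness along the stable and unstable foliations of an Anosov element. Two more applications of (F4) give smoothness along the weak stable foliation, and then on $M$.

**Step 1: a neutral bundle.** Put $\mathcal U=\bigoplus_{\nu|H=0}V_\nu$. This bundle is Hölder and contains $\sigma$. Choose $a'\in H$ on which no other weight of $V$ vanishes. By (1) and (F3), applied to $a'$ and its inverse, the bundles
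$$\bigoplus_{\nu(a')\ge0}V_\nu\qquad\text{and}\qquad\bigoplus_{\nu(a')\le0}V_\nu$$
are smooth along $W$. So their intersection $\mathcal U$ is neutral. Likewise $\mathcal U^*\subset V^*$ is neutral. Its holonomies are dual to those of $\mathcal U$, because the limit in Lemma 1 does not depend on $I$.

Define a finite-dimensional space of continuous functions on $W(x)$ by
$$Z_x=\mathcal P_x+\{\langle\xi,\sigma\rangle:\xi\in\mathcal P_x(\mathcal U^*)\}.$$
By Lemmas 1(4) and 4(1), it depends only on the leaf, and these spaces are permuted by $A$ and by holonomies. By Lemma 4(3), $\sigma|W(x)$ is smooth on any open set where all functions in $Z_x$ are smooth.

**Step 2: a Lie group.** Let $\mathcal G_x$ be the group of homeomorphisms of $W(x)$ preserving both $\mathcal P_x$ and $Z_x$. It embeds in $GL(Z_x)$, since $\mathcal P_x$ separates points.

Its image is closed. Indeed, suppose $\varphi_j^*\to T$ in $GL(Z_x)$. Then $T$ preserves $\mathcal P_x$, and the transposes of $T^{\pm1}|\mathcal P_x$ preserve the closed submanifold $\operatorname{ev}(W(x))$. They induce a diffeomorphism $\varphi$ of $W(x)$ and its inverse. We have $\varphi_j\to\varphi$ pointwise, so $T=\varphi^*$.

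Thus $\mathcal G_x$ is a Lie group, and it acts smoothly on $W(x)\subset\mathcal P_x^*$. For $f\in Z_x$, the function $\varphi\mapsto f(\varphi z)$ is a matrix coefficient, hence smooth on $\mathcal G_x$. The orbit map onto an open orbit is a submersion. Therefore *all functions in $Z_x$ are smooth on each open orbit of $\mathcal G_x$.*

**Step 3: case (a).** Let $d$ be the dimension of the orbit $\mathcal G_p\,p$. We show that $d=m$. Fix a Euclidean norm on $Z_p$ and put
$$\mathcal G(R)=\{\varphi\in\mathcal G_p:\|\varphi\|\le R,\ \|\varphi^{-1}\|\le R\}.$$

Let $z\in B(p,1)$ and let $n$ be large. Apply Lemma 2 to $x=b^{-n}z\in W(p)$, obtaining $y$ and $\psi$. Then $\varphi=b^n\psi b^{-n}$ belongs to $\mathcal G_p$ and sends $b^ny$ to $z$.

Both $b^ny$ and $z$ lie in $B(p,1)$. By Lemma 4(2), the $r$-jet norms at points of this ball are uniformly equivalent norms on $\mathcal P_p$, and likewise on $\mathcal P_p(\mathcal U^*)$. So (3) bounds the action of $\varphi^{\pm1}$ on these two spaces by $e^{o(n)}$. The space $Z_p$ is an equivariant quotient of their direct sum. Hence $\varphi\in\mathcal G(R_n)$, where $R_n=e^{o(n)}$ is independent of $z$. Also
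$$|\operatorname{ev}(z)-\operatorname{ev}(\varphi p)|\le R_n|\operatorname{ev}(b^ny)-\operatorname{ev}(p)|\le CR_ne^{-n}.\tag{6}$$

Let $\Omega=\{\varphi\in\mathcal G_p:\|\varphi-\mathrm{Id}\|\le\frac12\}$, a compact set. Take a maximal $\frac1{2R}$-separated subset $\{\varphi_i\}$ of $\mathcal G(R)$. It has at most $CR^q$ elements, where $q=2(\dim Z_p)^2$, and the translates $\varphi_i\Omega$ cover $\mathcal G(R)$.

The set $\operatorname{ev}(\Omega p)$ is a smooth image of a compact subset of the $d$-manifold $\mathcal G_p/\operatorname{Stab}(p)$. So it is covered by $Ce^{dn}$ balls of radius $e^{-n}$. It follows that $\operatorname{ev}(\mathcal G(R_n)p)$ is covered by $CR_n^qe^{dn}$ balls of radius $R_ne^{-n}$.

By (6), the embedded $m$-dimensional ball $\operatorname{ev}(B(p,1))$ is therefore covered by $e^{dn+o(n)}$ balls of radius $e^{-n+o(n)}$. This forces $d\ge m$.

So the orbit of $p$ is open, and $\sigma|W(p)$ is smooth near $p$. By $b$-invariance it is smooth on all of $W(p)$. For any $x\in M$, the lift of the map $\psi$ from Lemma 2 carries $\sigma|W(p)$ near $y\in B(p,N)$ to $\sigma|W(x)$ near $x$. This lift and its inverse have uniformly bounded jets at these points. Hence $\sigma$ is smooth along $W$.

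**Step 4: case (b).** Given $y\in M$, choose $g_j\in\Theta$ with $g_jx_0\to y$. The maps $g_j|W(x_0)$ are uniformly bi-Lipschitz. A subsequence converges on compact sets to a bi-Lipschitz homeomorphism $\varphi_y:W(x_0)\to W(y)$ with $\varphi_y(x_0)=y$. Its constants are independent of $y$.

By Lemma 4(2), each element of $\mathcal P_y$ or $\mathcal P_y(\mathcal U^*)$ is a limit of elements of the corresponding spaces at $g_jx_0$. Pull these back by $g_j$. Since $\sigma$ is continuous and finite-dimensional function spaces are closed under pointwise limits,
$$\varphi_y^*\mathcal P_y=\mathcal P_{x_0},\qquad \varphi_y^*Z_y\subset Z_{x_0}.$$
The first relation is an equality because the dimensions agree. For $y\in W(x_0)$ the second is an equality for the same reason. So $\mathcal G_{x_0}$ is transitive on $W(x_0)$, and $Z_{x_0}$ consists of smooth functions.

Choose $f_1,\dots,f_m\in\mathcal P_{x_0}$ forming coordinates near $x_0$. The functions $f_i\circ\varphi_y^{-1}\in\mathcal P_y$ are bounded on $B(y,1)$, uniformly in $y$. By Lemma 4(2), $\varphi_y^{-1}$ is smooth near $y$, with uniformly bounded derivatives of each order.

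For $\xi\in\mathcal P_y(\mathcal U^*)$ of norm at most $1$, the function $\langle\xi,\sigma\rangle\circ\varphi_y$ lies in a fixed bounded subset of $Z_{x_0}$. Composing with $\varphi_y^{-1}$ bounds the leafwise derivatives of $\langle\xi,\sigma\rangle$ at $y$, uniformly in $y$. By Lemma 4(2)–(3), $\sigma$ is smooth along $W$. ∎

**Corollary 6.** *The weight splitting of a smooth narrow $A$-bundle $V$ is smooth.*

*Proof.* Its projections are Hölder invariant sections of the narrow bundle $\operatorname{End}V$. ∎

## 6. Proof of Theorem A

By Proposition 3 and Corollary 6, the splitting $TM=T\mathcal O\oplus\bigoplus E_\lambda$ is smooth. Let $X_g$ be the vector field generating the flow $g^t$.

**An invariant connection.** Fix nonzero weights $\lambda,\mu$ of $TM$. Let $V_x$ be the space of pairs $(t,\Delta)$, where $t\in\mathbb R$ and $\Delta$ is a linear map from $1$-jets at $x$ of sections of $E_\lambda$ to $(E_\mu^*\otimes E_\lambda)_x$ satisfying
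$$\Delta(fY)=f\,\Delta Y+t\,(df|E_\mu)\otimes Y .$$
This defines a smooth $A$-bundle $V$. Its sections with $t=1$ are the partial connections on $E_\lambda$ along $E_\mu$. The subbundle $\{t=0\}$ is $E_\mu^*\otimes\operatorname{End}E_\lambda$, which has the single weight $-\mu\ne0$.

Some element of $A$ therefore contracts the affine space of continuous sections with $t=1$. Its unique fixed point is $A$-invariant, by commutativity. So $V$ is narrow with weights $0$ and $-\mu$, and the fixed section is smooth by Corollary 6.

Combine these partial connections, and complete the definition by
$$\nabla X_g=0,\qquad \nabla_{X_g}Y=[X_g,Y]+\lambda(g)Y\quad\text{for sections $Y$ of }E_\lambda .$$
The result is a smooth invariant connection on $TM$ which preserves the splitting. Parallel transport along the orbit segment $g^tx$, $0\le t\le1$, equals $Dg$ on $T\mathcal O$ and $e^{-\lambda(g)}Dg$ on $E_\lambda$. Denote it by $\bar Dg$.

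**Invariant tensors are parallel.** A smooth invariant tensor field $\tau$ lies in the zero weight part $\mathcal T_0$ of its tensor bundle, and $\mathcal T_0$ is a parallel subbundle. On $\mathcal T_0$ the maps $\bar Dg$ and $Dg$ agree, so $\tau$ is parallel along orbits. The restriction of $\nabla\tau$ to $E_\mu$ is an invariant section of $E_\mu^*\otimes\mathcal T_0$. That bundle has weight $-\mu\neq 0$, so the restriction vanishes. In particular, the torsion $T$ and curvature $R$ are parallel.

**Completeness.** Fix a frame at one point, consisting of the $X_g$ for a basis of $A$ and of bases of the $E_\lambda$. Let $K$ be the real Zariski closure of the holonomy group in this frame. Let $P\to M$ be the corresponding parallel principal $K$-bundle of frames. The group $K$ preserves the splitting and fixes $T$, $R$ and each $X_g$. So these objects have constant components on $P$.

By the structure equations, the standard horizontal vector fields and the fundamental vertical fields on $P$ span a finite-dimensional Lie algebra. The vertical fields are complete. So are the horizontal fields in orbit directions, because the curves $g^tx$ are geodesics.

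Geodesics tangent to $E_\lambda$ are also complete. Indeed, all sufficiently short initial vectors give geodesics defined on $[-1,1]$, and any vector in $E_\lambda$ can be made arbitrarily short by an element of $A$, which preserves $\nabla$.

The Lie algebra is thus spanned by complete fields. By Palais's theorem [P, Chapter IV], a finite-dimensional Lie algebra of vector fields generated by complete fields consists of complete fields. So $\nabla$ is complete, which proves part 1.

**The biquotient.** Lift $P$ to a bundle $\tilde P$ over the universal cover $\tilde M$. On a simply connected manifold with a complete connection satisfying $\nabla T=\nabla R=0$, every linear isomorphism of tangent spaces preserving $T$ and $R$ is the derivative of a unique affine automorphism [KN, Chapter VI, §7]. Hence the Lie group $G$ of affine automorphisms of $\tilde M$ preserving $\tilde P$ acts simply transitively on $\tilde P$.

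Identify $\tilde P$ with $G$. Then $K$ is identified with the stabilizer of a point of $\tilde M$, and the principal action is right multiplication. The deck group is a discrete subgroup $\Gamma\subset G$, and $M=\Gamma\backslash G/K$.

The horizontal lifts of the $X_g$ generate the action $\bar Dg$ of $A$ on $\tilde P$. This action commutes with $G$, so it is right multiplication by a homomorphism $\iota:A\to G$. It also commutes with the principal action, so $\iota(A)$ centralizes $K$. This proves part 2.

**Compactness of $K$.** A metric as in part 3 is a Hölder invariant section of $\operatorname{Sym}^2E_\lambda^*$ for the twisted action $e^{2\lambda(g)}g_*$. This bundle has the single weight $0$. The metric is smooth by Theorem 5. It is parallel along each $E_\mu$ by the weight argument above, and along orbits because $\bar Dg$ preserves it.

Hence $K\subset\prod_\lambda O(E_\lambda)$. This group is compact, and it is finite if the $E_\lambda$ are lines. In the latter case a component of $\Gamma\backslash G$ is a finite cover of $M$ on which the action is homogeneous. ∎

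## 7. Proofs of Theorems B and C

We use the theorem of Benoist and Labourie [BL]: *a topologically transitive smooth Anosov diffeomorphism of a closed manifold, with smooth stable and unstable bundles and a smooth invariant connection, is smoothly conjugate to an affine Anosov map of an infranilmanifold.*

**Lemma 7.** *Assume the hypotheses of Theorem A. Let $\Sigma\subset M$ be a closed connected submanifold with $T\Sigma\oplus T\mathcal O=TM$ along $\Sigma$. Let $f$ be a diffeomorphism of $\Sigma$ of the form $f(x)=g(x)x$, where $g:\Sigma\to A$ is smooth and takes values off the walls. Then $f$ is smoothly conjugate to an affine Anosov map of an infranilmanifold.*

*Proof.* Identify $T\Sigma$ with $TM/T\mathcal O=\bigoplus E_\lambda$. Then $D_xf$ is the derivative at $x$ of the element $g(x)$. Each function $\lambda(g(x))$ has constant sign and is bounded away from zero. So $f$ is Anosov, with smooth stable and unstable bundles.

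Vector fields on a local orbit space correspond to local sections of $\bigoplus E_\lambda$ commuting with all the $X_g$. If $Y,Y'$ are such sections, so is $\nabla_YY'$, by invariance of $\nabla$. This defines a connection on the local orbit spaces, compatible with the action. It induces a smooth $f$-invariant connection on $\Sigma$.

It remains to prove transitivity. No element of $A$ can contract volume everywhere, so $\sum(\dim E_\lambda)\lambda=0$. If an element $g'\in A$ fixes $x$, the eigenvalues of $D_xg'|E_\lambda$ have modulus $e^{\lambda(g')}$. Hence $|\det D_xf^n|=1$ whenever $f^nx=x$.

By [B, Theorem 4.11], a basic set is an attractor exactly when the pressure of $-\log|\det Df|E^u|$ on it is zero. The corresponding Hölder potentials for $f$ and $f^{-1}$ have the same periodic sums, hence the same pressure on each basic set. So an attractor of $f$ is also a repeller. It is then saturated by stable and unstable leaves, and so equals $\Sigma$. Thus $f$ is transitive, and [BL] applies. ∎

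**Proof of Theorem B.** Apply Lemma 7 to a fiber of the suspension and an Anosov element $f$ of $\mathbb Z^k$. After a smooth conjugacy, $f$ is affine. Every other element of $\mathbb Z^k$ lifts to the canonical finite nilmanifold cover, where it commutes with a power of a lift of $f$. A homeomorphism commuting with an affine Anosov map of a nilmanifold is affine [W]. So the whole action is affine. ∎

**Proof of Theorem C.** For a TNS action every coarse weight satisfies (a). The statement for $\mathbb Z^k$ therefore follows from Theorem B.

For $\mathbb R^k$, let $\omega$ be the $A$-valued $1$-form with $\omega(X_g)=g$ and kernel $\bigoplus E_\lambda$. It is smooth and invariant. The invariant form $d\omega$ can pair two weight bundles nontrivially only if their weights add to zero. By the TNS condition this leaves only $T\mathcal O\times T\mathcal O$, where $d\omega$ vanishes because the $X_g$ commute. So $\omega$ is closed.

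We show that the periods of $\omega$ form a lattice. Following Tischler, choose a closed form $\omega'$ with periods in $\mathbb Q^k$ that is $C^0$-close to $\omega$. Its period group $\Lambda'$ is discrete, and integration gives a submersion $M\to A/\Lambda'$. So $\Lambda'$ is a lattice and this map is a fibration. The fiber $\Sigma$ is transverse to the orbits. It is connected because $\pi_1M\to\Lambda'$ is onto.

For $\ell\in\Lambda'$, let $X'_\ell$ be the vector field tangent to the orbits with $\omega'(X'_\ell)=\ell$. Its time-one map restricts to a diffeomorphism $f(x)=g(x)x$ of $\Sigma$. Here $|g(x)-\ell|\le\delta|\ell|$, with $\delta\to0$ as $\omega'\to\omega$. Take $\delta$ small and the direction of $\ell$ close to a fixed Anosov direction. Then Lemma 7 applies.

An affine Anosov map of an infranilmanifold acts hyperbolically on first real cohomology, so $f^*$ fixes no nonzero class in $H^1(\Sigma;\mathbb R)$. Every class restricted from $M$ is fixed, since $f$ extends to a map of $M$ isotopic to the identity. Thus every class in $H^1(M;\mathbb R)$ vanishes on $\pi_1\Sigma$ and comes from the torus $A/\Lambda'$. It follows that $\dim H^1(M;\mathbb R)=k$.

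A nonzero linear combination of the components of $\omega$ vanishes nowhere, so it is not exact. These components therefore form a basis of $H^1(M;\mathbb R)$, and the period group $\Lambda$ of $\omega$ is a lattice.

Integrating $\omega$ now gives an $A$-equivariant fibration $M\to A/\Lambda$ with connected fibers. The action is the suspension of the action of $\Lambda$ on a fiber, which is smoothly conjugate to an affine action by Theorem B. ∎
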